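# The classification of convex uniform polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex uniform polytope of dimension at least five is either Wythoffian or a Cartesian product. Together with the known lists in dimensions three and four, this classifies the convex uniform polytopes in all dimensions. The proof uses no computer.

## 1. Introduction

All polytopes are convex. Points, segments and regular polygons are *uniform*. A polytope of dimension at least 3 is uniform if it is vertex-transitive and its facets are uniform.

A uniform polytope is *Wythoffian* if it is the convex hull of an orbit of a finite reflection group. Equivalently, it is invariant under every *edge reflection*, the reflection in the perpendicular bisector of an edge. Products are always orthogonal. A polytope of positive dimension is *prime* if it is not a product of two such polytopes.

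Call the following polytopes *sporadic*: the p-gonal antiprisms (p ≥ 4), the snub cube, the snub dodecahedron, the snub 24-cell and the grand antiprism. Let 𝒞 be the class of products of Wythoffian and sporadic polytopes of equal edge length. Its members are uniform, and it is closed under taking faces.

**Previous results.**

* Every uniform polytope of dimension at most 4 lies in 𝒞. This is classical in dimension 3. In dimension 4 it was announced by Conway and Guy [3] and proved by Möller [7]. We use this theorem as the base of an induction.
* G. and R. Blind [2] classified the uniform polytopes with regular facets in all dimensions.
* Self [8] recently described the infinite families of polytopes with regular 2-faces. In each dimension finitely many exceptions remain, and these are not determined.

The classification of uniform polytopes has been open in every dimension d ≥ 5; see for example [1].

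**Theorem.** *Every prime uniform polytope of dimension d ≥ 5 is Wythoffian. Hence, in every dimension, the uniform polytopes are exactly the members of 𝒞.*

**Corollary.** *Up to similarity, the number of prime uniform d-polytopes is 57, 152, 356, 708 for d = 5, 6, 7, 8, and 7·2^(d−2) + 2^(⌈d/2⌉−1) − 3 for d ≥ 9.*

**Method.** Matteo [6] classified the combinatorially two-orbit polytopes by following local mirror symmetries through the boundary sphere to obtain a finite Coxeter group. He excluded the remaining local types by angle sums. We use the same scheme, but our mirrors are initially symmetries only of individual facets. We show that two adjacent facets essentially determine all the facets around a face of codimension 3. An edge reflection then spreads over the whole boundary. Dihedral angle sums are also the basic tool of [7].

## 2. Dihedral angles in 𝒞

Edges have length √2. A uniform polytope F has a centre o_F in its relative interior, equidistant from its vertices. The centre of a face is the orthogonal projection of o_F. We identify parallel copies of a factor, and write R/e for a base of a prism R with segment factor e. Put

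δₙ = arcsin(1/(n+1)), so δ₁ = 30°, δ₂ ≈ 19.47°, δ₃ ≈ 14.48°.

### Diagrams

We recall Wythoff's construction [4, 5]. The edge vectors of a Wythoffian polytope F form a root system Φ(F), with all roots of squared length 2. Its group W(F) is generated by the edge reflections.

For a vertex v, choose simple roots, or *nodes*, a with ⟨o_F − v, a⟩ ≥ 0. This number is 1 (the node is *ringed*) or 0. A bond m between a and b means ⟨a,b⟩ = −2cos(π/m). The components of the diagram correspond to the prime factors.

We always use this diagram. Every root is an edge vector, so a component with an even bond m ≥ 4 has ringed nodes on both sides of that bond. For example, the hexagon has type A₂, and the cube has type A₁×…×A₁.

A set J of nodes is *active* if each of its components contains a ringed node. Up to W(F), chains of faces correspond to chains of active sets, by J ↦ conv(W_J v).

Outside type F₄, the set J is the diagram of its face, with one exception. Write the nodes of B_m as

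s₀ = f₁, s_j = (f_{j+1} − f_j)/√2,

where the f_j are orthogonal roots. The node s₀ is ringed. A *cube component* {s₀,…,s_i}, with i ≥ 1 and only s₀ ringed, represents the cube f₁×…×f_{i+1}.

### Terminology

Let G be a facet of R ∈ 𝒞. Write R = U×B and G = U′×B with U prime.

* R *extends* the prime factors of U′.
* R is *thin of order n* over G if U has type Aₙ and U′ arises by deleting an end node. Order 1 means that R is a prism over G.
* R and R′ are *alike* over G if some isometry R → R′ fixes G pointwise. They then extend the same factors.

Now let two facets R, R′ of F ∈ 𝒞 meet in a face G of codimension 2, at angle θ. We call F *split* at G if R and R′ come from different prime factors. Then θ = 90°. Otherwise θ is an angle of one prime factor.

If that factor is Wythoffian, G corresponds to a set J omitting two nodes a, b. Write a = x_a − λ_a with x_a orthogonal and λ_a parallel to G. Then λ_a is a dominant weight for J. There are two cases.

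*Ordinary.* R and R′ correspond to J+a and J+b, and

cos θ = (⟨a,b⟩ − ⟨λ_a,λ_b⟩)/(|x_a||x_b|).  (1)

This angle is obtuse, since nonzero dominant weights of a connected diagram have positive inner product. It is at least 120° if a and b are joined, and at least 135° if the bond is 4.

*Mirror.* The node b is unringed and joined only to a, by an odd bond m. Then R corresponds to J+a. The reflection in b, called the *mirror of F at G*, fixes G pointwise and exchanges R and R′. Here

cos θ = 1 − 4cos²(π/m)/|x_a|².  (2)

We use the following standard numerical facts. Angles of sporadic polytopes are obtuse, and are at least 120° except at the bases of antiprisms. Angles in types H₃, F₄, H₄ are at least 116°, 120°, 144° respectively. Ordinary angles in type H₄ exceed 157°.

### Absorbing angles

Suppose the omitted nodes are s_i, s_{i+1} in a factor of type B, where i ≥ 1 and s₁,…,s_i are unringed. We then say that F *absorbs* the segment factors f₁,…,f_i of G.

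One of the two facets, the *short* one, is G×e′ with e′ = f_{i+1}. The other, R′, is thin of some order n, and its node s_{i+1} has inner product −√2 with e′. Thus θ ≥ 135°.

The same coordinates show the following for an absorbed segment e.

**(A)** At R′/e, the polytope F has an obtuse angle ψ with tan²ψ = 1/(n+1), so ψ > 144.7°. Its second facet there is thin of order n+1. That facet extends the Aₙ factor of R′ and has (e′−e)/√2 as an edge vector.

**Lemma 1.**

(a) *F is acute at G exactly when F = A⁺×B, R = A×B and G = A′×B, where R is thin of some order n and A⁺ arises by appending an unringed node to the end a of A. This is a mirror angle, and θ = 90° − δₙ. We call n its order.*

(b) *If θ = 90° and F is not split, then R and R′ are alike and not thin.*

(c) *If R is thin of order n and θ is obtuse, then θ ≥ 90° + δₙ, unless the factor is a pentagon or an antiprism. For n = 1 the only exceptional values are 108° (pentagon) and 103.8…° (square antiprism).*

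*Proof.* The numerical facts cover sporadic and F₄ factors, and absorbing angles are at least 135°. Consider the remaining cases.

Fundamental weights have squared length at least 1/2. Those of squared length below 1 are the end weights of A_{n−1}, with value (n−1)/n. So |λ_a|² < 1 exactly when R is thin, and then |x_a|² = (n+1)/n. Formula (2) gives (a), (b) and the mirror case of (c).

In the ordinary case of (c), either a and b are joined, or both are joined to A′. In the latter case ⟨λ_a,λ_b⟩ ≥ 1/n and |x_b|² ≤ (n+1)/n. Apply (1). ∎

At an ordinary non-absorbing angle of type A, B, D or E, the node a is the only root of R of least positive height over G whose products with all nodes of J are nonpositive. Indeed, such a root r satisfies 2 = ⟨r,a⟩ + ⟨r,r−a⟩ ≤ ⟨r,a⟩. So if R and R′ are alike, then λ_a = λ_b. If moreover a and b are not joined, then

cos θ = −|λ_a|²/(2 − |λ_a|²).  (3)

In particular, in these types, alike thin facets of order n ≥ 2 meet either acutely or with cos θ = −(n−1)/(n+1).

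**Lemma 2.**

(a) *A prime factor of G that neither R nor R′ extends is a factor of F, unless it is absorbed.*

(b) *Suppose F has no sporadic or F₄ factor. If F is not absorbing at G, then Φ(R) ∪ Φ(R′) generates Φ(F) by reflections, so R ∪ R′ determines F. If F is absorbing, it is determined by R ∪ R′, the choice of short facet and the set of absorbed segments.*

*Proof.* (b) The split case is clear. In the ordinary case every node is an edge vector of R or R′, unless F is absorbing. In the absorbing case the roots (e′−e)/√2 supply what is missing. In the mirror case the reflections in a and in its mirror image generate the reflection in b.

(a) We may assume F is prime. If (b) applies, the claim follows from the irreducibility of Φ(F). In a sporadic polytope no two non-prime facets are adjacent. In type F₄, adjacent non-prime cells are two prisms that extend different edges of a common square. ∎

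## 3. Rings

We prove the Theorem by induction on d. The factors of a product are congruent to proper faces, so products need no argument. **From now on P is a prime uniform polytope of dimension d ≥ 5 whose facets lie in 𝒞.**

Let G be a face of codimension 3. The facets containing G form a cycle, the *ring* at G, of length k ≥ 3. Projecting along G gives a pointed 3-dimensional cone. Its rays correspond to the ridges through G, and its face angles are the angles of the facets at G.

**(R1)** These angles have sum less than 360°, and each is less than the sum of the others. Each is at least 60°. Hence k ≤ 5, a ring with k = 4 has an acute facet, and a ring with k = 5 has at least four.

**(R2)** The vector c = o_P − o_G is interior to the cone. The unit ray x of a ridge R satisfies ⟨c,x⟩ = |o_R − o_G|.

**(R3)** Given o_P and a facet F, its neighbour N across a ridge R is determined by its alikeness class over R. Indeed, in the plane orthogonal to R, the unit ray of N has product |o_N − o_R| with o_P − o_R. It lies on the side of that vector opposite to F.

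The next lemma is a standard property of Delaunay subdivisions.

**Lemma 3.** *Distinct vertices of P are adjacent or at distance at least 2. Hence two edges at a vertex make an angle of 60° or at least 90°.*

*Proof.* Write y = w′ − w = Σcᵢuᵢ, with cᵢ ≥ 0 and uᵢ the edge vectors at w. Taking products with o_P − w gives Σcᵢ = |y|²/2. Also Σcᵢ⟨y,uᵢ⟩ = |y|². So some uᵢ has ⟨y,uᵢ⟩ ≥ 2, that is, |y − uᵢ|² ≤ |y|² − 2. This shows first that all squared distances are at least 2, and then that y = uᵢ if |y|² < 4. ∎

**Lemma 4.** *P has no facets U×V′ and U′×V meeting at a right angle in a ridge U′×V′.*

*Proof.* Suppose it has, with dim U ≥ 2. Let U₁ be a facet of U adjacent to U′, and put U″ = U₁ ∩ U′. At G = U″×V′, let x₁, x₂, x₃ be the unit rays of U₁×V′, U′×V′, U″×V. Then x₃ is orthogonal to x₁ and x₂. Put tᵢ = ⟨c,xᵢ⟩.

Suppose k ≥ 4, and let x₄ follow x₃. By convexity ⟨x₄,x₃⟩ > 0. So the facet between them is acute of some order n, and t₄ = t₃. Write

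x₄ = ξ + x₃/(n+1), c = c₀ + t₃x₃.

In the plane of x₁ and x₂, the line of x₁ separates ξ from c₀. Therefore

t₃·n/(n+1) = ⟨c₀,ξ⟩ < t₁⟨x₄,x₁⟩.

Thus ⟨x₄,x₁⟩ > 0. If k = 4, the facet between x₄ and x₁ is acute. If k = 5, all facets except U′×V are acute. In either case the ridges of x₁, x₃, x₄ are alike.

The first two of these ridges extend no common factor, so all three are prisms. Then n = 1 and t₁ = t₃, whence ⟨x₄,x₁⟩ > 1/2. This contradicts Lemma 3.

So k = 3. By Lemma 1(b) the third facet is U₁×V, and it is again perpendicular to U×V′. Repeating the argument, U₁×V is a facet of P for every facet U₁ of U.

If dim V ≥ 2, the same holds with U and V exchanged, so P = U×V. If V is a segment, the vertices of U×V′ have no edges other than those of U×V. By vertex-transitivity the vertices of the opposite base have the same degree, so they have no others either. Again P = U×V, contrary to primality. ∎

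**Lemma 5.** *If two consecutive facets of a ring are split, then k = 4.*

*Proof.* Write them as F = T×V and T*×V, with V prime and G = S×V′. By (R1), k ≤ 4. Suppose k = 3. The third facet N is then perpendicular to both.

By Lemma 4, V′ is not a factor of N. So N absorbs a segment factor e of V′, and we may assume that T*×V′ is the short ridge.

Consider the ring at T×(V′/e). Let u be the unit ray along e. Let x and z be the second unit rays of F and N, at angles θ and ψ from u. By (A), ψ > 144.7°, and the ridge of z extends a factor of T. So this ridge is not a prism and is not alike to the ridge of x. If ν is the inner unit normal of F, then

z = cos ψ·u + sin ψ·ν, ⟨z,x⟩ = cos ψ cos θ.

Since V is prime, θ is obtuse or 60°.

If θ is obtuse, all the remaining facets are acute. This follows from the formula when k = 3, and from (R1) otherwise. Then the ridges of x and z are alike, a contradiction.

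Let θ = 60°, so that the ridge of x is a prism. If k = 3, the third angle lies strictly between 114° and 120°, contrary to Lemma 1(c).

Otherwise the remaining angles have sum below 155.3°. So there are two of them, and they are not both acute. By Lemma 1, the fourth unit ray x′ belongs to a prism and satisfies ⟨x′,x⟩ = 1/2 and ⟨x′,z⟩ = 0.

Since ⟨x′,ν⟩ > 0, we get ⟨x′,u⟩ > 0. Lemma 3 gives ⟨x′,u⟩ = 1/2. Then ⟨x′,ν⟩² = 2/3 and tan²ψ = 3/8, contrary to (A). ∎

## 4. Exceptional faces

**Lemma 6.** *Let X be a prime face with 2 ≤ dim X ≤ d−2. Suppose that every facet having a translate of X as a face has it as a factor. Then all dihedral angles of X are less than 90° + δ_{d−dim X}.*

*Proof.* Let X×Y be a facet, and let X′ and Y′ be facets of X and Y. The neighbour across X×Y′ has the form X×Y₂. Both facets are split at X′×Y′, so this ring has length 4.

Its other two angles are below 120°, and one is acute. Hence its fourth ridge is alike to X′×Y or X′×Y₂, and extends no factor of X′. By Lemma 2(a), the neighbour of X×Y across X′×Y has the form X′×Z.

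Suppose X′ meets another facet of X in X″ at an angle θ ≥ 90°. At X″×Y, both neighbours of X×Y are split. By Lemma 5 and (R1), there is a fourth facet, acute of some order n, and θ < 90° + δₙ. Thus Z is thin of order n over Y. Write Z = Z₀×Y₁ and Y = Y₀×Y₁, with dim Z₀ = n.

Choose Y so that n is maximal. Suppose dim Y₁ ≥ 1, and take Y′ = Y₀×Y₁′ for a facet Y₁′ of Y₁. At X′×Y′, the facets X×Y₂, X×Y and X′×Z are split, so the fourth facet is acute of order n. It is thin of order n+1 over X′×Y₂, contradicting maximality. Hence n = dim Y + 1 = d − dim X. ∎

**Proposition 7.** *Every prime proper face of P is Wythoffian of type A, B, D or E.*

*Proof.* We exclude the other primes X in this order:

1. the grand antiprism;
2. antiprisms and snub polyhedra;
3. the snub 24-cell;
4. type H₄;
5. type H₃;
6. p-gons with p ∉ {3,4,6,8};
7. type F₄.

At each stage X lies in no larger prime proper face. So Lemma 6 applies if dim X ≤ d−2. It gives a contradiction, since the polygons have angles at least 108° > 90° + δ₃, and every other X has an angle above 90° + δ₂.

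It remains to treat d = 5 with X a facet. We choose a 2-face G of X, with angle θ. By (R1), the ring at G has length 3 in each of these situations:

* θ ≥ 120°, and neither cell of X at G is thin;
* θ > 150°, and the two cells are not both prisms over G.

One of them holds in each case below. We show that both neighbours of X must be split, which contradicts Lemma 5.

*Grand antiprism or 120-cell.* Take a pentagon, so θ = 144°. A non-split neighbour has angle at least 144°, which is too large.

*Snub 24-cell.* Take a triangle between two icosahedra, so θ = 120°. A non-split neighbour is a snub 24-cell or of type H₄, with angle at least 120°. So one neighbour is split, and the third ridge is a prism. If the other neighbour were not split, it would have an ordinary H₄ angle, which is too large.

*Type H₄, not regular.* If one of the two middle nodes is ringed, let G correspond to those two nodes, so θ ≈ 157.76°. Otherwise both end nodes are ringed, and we take a pentagon, with θ = 162°.

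One cell at G has type H₃. The neighbour across it is split, because 157 + 144 + 60 > 360. So the third ridge is a prism, and the last angle lies strictly between θ − 90° and 270° − θ. By Lemma 1 it is split or equals 108°. The value 108° requires the second cell of X to be a prism over G. This happens only for θ = 162°, where the strict inequality excludes it.

*600-cell.* Here θ = 150° + δ₃, and both cells are thin of order 3. Suppose one neighbour is acute. Then the other has an angle between two tetrahedra lying strictly between 88° and 120°, which (2) and (3) exclude. So neither is acute, and Lemma 1(c) with (R1) makes both split.

*Type F₄, both end nodes ringed.* Let G be the square given by the end nodes, so θ = 180° − δ₂. The cells are thin of order 2 and extend different edges of G.

Suppose one neighbour is acute. Then the other has an angle strictly between 90° and 90° + 2δ₂ < 129°. Its ridges have order 2 and extend different edges, so (1) gives cosine at most −2/3, a contradiction. So neither is acute, and Lemma 1(c) with (R1) makes both split.

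*Type F₄, an end node unringed.* Let G omit that node and the adjacent one. Then θ = 120°, and both cells have type B₃. A non-split neighbour has type B₄ or F₄. It has either angle 120° and a second cell that is not a prism over G, or angle 150°. So one neighbour is split. If the other were not, the angles would be 120°, 90°, 150°, contrary to (R1). ∎

The exceptions in Lemmas 1(c) and 2(b) have now disappeared. In particular, an angle at a thin ridge of order n is 90° − δₙ, or split, or at least 90° + δₙ. Together with (R1), this gives the following.

**Lemma 8.** *A ring with k ≥ 4 and no two consecutive acute facets has one of these forms, where H is not acute.*

* **Type I:** *(acute of order n, split, H, split), with the angle of H below 90° + δₙ.*
* **Type II:** *(acute of order n, split, acute of order n′, H), with the angle of H below 90° + δₙ + δ_{n′}.*

## 5. Acute angles of the largest order

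Call a mirror angle of a facet F *balanced* if its mirror exchanges the two neighbours of F in the ring. Our main task is to show that every mirror angle is balanced. We use the following comparison.

**(C)** Let s be the mirror of an unbalanced angle of F, and let R be one of its ridges. Then the neighbours N and N′ of F across R, in P and in sP respectively, are different. Suppose a facet T of F is adjacent to R and has s as an edge reflection. Then s preserves the neighbour F* across T. So the rings of P and sP at R ∩ T share F and F*, but continue with N and N′ respectively.

**Proposition 9.** *Every acute angle of order n = d−2 is balanced.*

*Proof.* The facet F has type A_{n+1}, with n ≥ 3 and last nodes a, b. The group W(F) permutes transitively d ridges R₁,…,R_d of F, which meet pairwise at acute angles. Let Nᵢ be the neighbour across Rᵢ. The stabiliser of Rᵢ is W(Rᵢ), and it preserves Nᵢ.

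Say that Nᵢ and N_j have the same *kind* if they are equivalent under W(F). We must show that there is only one kind. Suppose there are more.

We name five kinds by the node added to the diagram of Rᵢ:

* M: an unringed node joined to a by a bond 3, so that Nᵢ is acute;
* D: a node joined to the predecessor of a by a bond 3, and ringed exactly when a is;
* Z_m, for m = 2, 3, 4: a ringed node with bond m to a and no other bond.

Thus Z₂ is the prism.

**Step 1: rings with two kinds.** The face G = Rᵢ ∩ R_j is prime of dimension at least 2. So nothing is absorbing at G, and a kind is determined by its second ridge and its angle at G.

Diagrams have no cycles. So two kinds with alike second ridges are either M and D, or two of the Z_m. This covers k = 3. The case k = 5 is impossible, since 5(90° − δ₃) > 360°.

Let k = 4. If neither neighbour is acute, Lemma 8 leaves only

(i) (F, Z₂, G×triangle, Z₃).

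If one neighbour and the opposite facet are acute, all four ridges are alike. Then (3) and (R1) give

(ii) (F, M, acute, D), with n = 3.

If one neighbour is acute and the opposite facet is not, the two non-acute angles have sum below 180° + 2δₙ < 210°. One is split, so their common ridge is a prism, and then both are split. This gives

(iii) (F, M, split, Z₂).

In particular, only the five named kinds occur.

**Step 2: F is a simplex.** Otherwise deleting the first node of F gives a facet T to which (C) applies. At the prime face G₂ = R ∩ T, the facet F has angle 90° + δₙ. Its two ridges there are thin of order n and are not alike.

We claim that a ring at G₂ with k ≥ 4 has Type I. It cannot have k = 5, since then the two ridges would be alike. Suppose a neighbour of F is acute. Then all acute facets have order n, and there are at most two. By (R1) there are exactly two, and the last facet is split. But all four ridges then extend G₂, so no facet is split. This proves the claim.

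The two rings in (C) do not both have length 3, by Lemma 2(b). They do not both have Type I, since then N and N′ would both be prisms. So one has Type I, which makes F* a prism over T, and the other has length 3.

In the latter, a neighbour of kind other than Z₂ has a prism over G₂ as its second ridge. This is false for M, D, Z₃ and Z₄, whose new node is joined to a node of G₂.

**Step 3: reduction to two kinds.** Now G is a simplex. Scale the ray x of a simplex ridge and the ray z of a prism ridge so that

|x|² = 1 + 1/n, ⟨c,x⟩ = 1/n, |z|² = 2, ⟨c,z⟩ = 1.

The two rays of a facet have the following inner products.

| Facet | simplex | D | Z₂ | Z₃ | Z₄ |
|---|---|---|---|---|---|
| Product | 1/n | −(n−1)/n | 0 | −1 | −√2 |

In a ring (F, M, D) of length 3, these equations make c the midpoint of the two rays of D. This contradicts (R2).

In a ring (F, Z₂, Z_m) of length 3 with m ≥ 3, we have ⟨x₂,z⟩ = 0 and ⟨x₁,z⟩ = −μ ≤ −1. Write c = α₁x₁ + α₂x₂ + γz with positive coefficients. The product with x₂ gives α₁ < 1. The products with z and x₁ − x₂ give γ = (1 + μα₁)/2 and α₁ = α₂ + μγ. Hence α₁ > 1, a contradiction.

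So the only pairs of kinds that can occur together are {Z₃,Z₄}, {Z₂,Z₃}, {M,Z₂} and {M,D}. No three kinds are pairwise compatible. Thus there are exactly two kinds, and one of them occurs at least twice. By Lemma 8, a ring in which both neighbours of F are obtuse has length 3.

**Step 4: the four pairs.** Project the rays orthogonally along c. Each facet then subtends an angle below 180°, which we call its *turn*. The turns in a ring sum to 360°.

The length |c| is the same for all simplices G. Let σ, χ, ζ_m be the turns of a simplex, D and Z_m. Then 90° − δₙ < σ < χ and ζ₂ < ζ₃ < ζ₄.

*The pair {Z₃,Z₄}.* We would have σ + ζ₃ + ζ₄ = 360° = σ + 2ζ_m for m = 3 or 4, which is impossible.

*The pair {M,D}.* By (ii), d = 5 and 3σ + χ = 360°. If a simplex facet had two neighbours of kind D, then σ + 2χ = 360°. This gives σ = 72° < 90° − δ₃, so it cannot happen.

We may therefore assume that N₁, N₂, N₃ are simplices. For j = 2, 3, the ring through N₁, F, N_j must be completed by a facet of kind D, by its turns. So N₁ has two such neighbours, a contradiction.

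*The pair {Z₂,Z₃}.* In ring (i), name the rays x₁, x₂, z, z′ in cyclic order.

If Z₃ occurs twice, then σ + 2ζ₃ = 360°. So the turn from x₂ to z′ is ζ₃, and ⟨x₂,z′⟩ = −1. The products with x₂, z, z′ now give c = x₂ + z′. Hence ζ₃ = 180°, which is impossible.

If Z₂ occurs twice, Lemmas 5 and 8 give a ring (F, Z₂, G×Q, Z₂), with Q a triangle or a square. Comparing turns with (i) excludes the triangle. For the square the ring is symmetric, and we may choose coordinates

x₁ = (−1, 0, 1/√n), x₂ = (0, −1, 1/√n), z = (√2, 0, 0),

c = (1/√2, 1/√2, 1/√n + √(n/2)).

The same coordinates serve in (i), where ⟨z′,z⟩ = ⟨z′,c⟩ = 1 and ⟨z′,x₁⟩ = −1. These equations make the second coordinate of z′ equal to

√2·[1/2 + (1 − 1/√2)(1 + n/√2)] ≥ 2.

This contradicts |z′|² = 2.

*The pair {M,Z₂}.* The turns in (iii) are σ, σ, ζ₂, ζ₂. So c is a positive combination of z and the ray x between the two simplices. The equations of Step 3 give c = x + z and ⟨x,z⟩ = −1. Hence |c|² = 1 + 1/n, the circumradius of P is √2, and cos σ = 1/(n+2).

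Thus 4σ < 360°. For n = 3 we also find cos χ = −3/5, so 3σ + χ > 362°. No ring therefore contains three consecutive simplices, and M occurs only once, say as N₁.

Place P, centred at 0, in the hyperplane w₀ + … + w_d = 0, with

F = conv{εᵢ − ε₀ : 1 ≤ i ≤ d},

where the εᵢ are the standard basis vectors. Let R_j omit ε_j − ε₀. By (R3), the prism N_j has lateral edge ε₀ − ε_j for j ≥ 2.

For distinct j, l ≥ 2, the fourth facet at R_j ∩ R_l is then a product of that face with a triangle. Its vertices are integral, and its inequality is

w₀ + w_j + w_l ≥ −1.

The vertex v = ε₁ − ε₀ is adjacent to ε_j − ε₀ and ε₁ − ε_j for all j ≥ 2. Suppose it has another neighbour w. Then w₁ − w₀ = 1. By Lemma 3, each of w_j − w₀ and w₁ − w_j is 1 or at most 0. So every coordinate equals w₁ or w₀.

Let these values occur p and q times. Then 2 = |w|² = pq/(p+q), so (p,q) is (3,6), (4,4) or (6,3). For suitable j and l we get

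w₀ + w_j + w_l = −3p/(p+q) ≤ −1.

This is impossible, since w is not integral.

So the ends of each edge at v have exactly d−2 common neighbours. But the ends of an edge of R₁ have d−1 common neighbours in F ∪ N₁. This contradicts vertex-transitivity. ∎

**Lemma 10.** *Two consecutive acute facets of a ring have order d−2, and then all facets of the ring are acute. Hence every ring with k ≥ 4 has Type I, has Type II, or consists of four acute facets.*

*Proof.* For order d−2, Proposition 9 shows that all facets are acute.

Suppose the order n is smaller. The two facets have the form A⁺×B, with common ridge A×B and dim B ≥ 1. For a facet B′ of B, both are split at A×B′. So this ring has length 4.

Their outer ridges there are thin of order n+1 and extend A. One of the other two facets is acute. Both ridges of the last facet therefore extend A, so it is not split. By (R1) and Lemma 1(c), it is acute too.

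We have obtained a ring (acute, acute, split, split) of order n+1. Iterating gives such a ring of order d−2, a contradiction. ∎

## 6. Common factors and rings of length three

**Lemma 11.** *Let the facets F = T×V and F\* = T\*×V meet in a ridge S×V, with dim V ≥ 1.*

(a) *For each facet V′ of V, the ring at S×V′ has one acute and three split facets. The facet opposite the acute one, called the* middle *facet, is F or F\*. It equals S×V′×square.*

(b) *V is a cube. If dim V ≥ 2, the middle facet is the same for all V′.*

(c) *F and F\* are thin over S×V.*

*Proof.* The shape of the ring follows from Lemmas 5 and 10. In particular, the neighbours across T×V′ and T*×V′ have V′ as a factor.

Let facets V′ and V₁ of V meet in V″ at angle θ. In each of the rings at T×V″ and T*×V″, the angle θ lies between two split facets. By Lemma 5 there is a fourth facet, with angle below 180° − θ.

If θ ≥ 90°, that fourth facet is acute and its ridges are alike. Let U be the prime factor in which T* differs from S. The neighbour across T*×V′ extends U exactly when F* is not the middle facet. Consequently:

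(∗) If θ ≥ 90°, then V′ and V₁ have the same middle facet.

Now let V be prime of dimension at least 2. Suppose that V′ and V₁ have the same middle facet, say F*. At S×V′, let y, β, α be the unit rays of S×V, T*×V′, T×V′, and let α′ be the fourth unit ray. Let ν be the inner unit normal of F*. Then

α = sin γ·ν + cos γ·β, α′ = sin γ′·ν + cos γ′·y,

where γ and γ′ are obtuse by convexity.

Write c = hν + t_β β + t_y y, put t = ⟨c,α⟩, and let n be the order of T over S. Since α and α′ bound the acute facet,

sin γ sin γ′ = 1/(n+1),

t = h sin γ − t_β|cos γ| = h sin γ′ − t_y|cos γ′|.  (4)

Here t_y is the distance from o_V to V′, and t_β is the distance from o_U to a facet of U. The quantities γ, n, t, h do not depend on V′. So γ′ and t_y are the same for V′ and V₁. The corresponding rays α′ and α′₁ satisfy

⟨α′,α′₁⟩ = 1 − cos²γ′·(1 + cos θ).

The fourth facet at T×V″ has alike thin ridges of order n+1, with rays α′ − α/(n+1) and α′₁ − α/(n+1). If it is acute, then ⟨α′,α′₁⟩ = 1/(n+1), so

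cos²γ′·(1 + cos θ) = n/(n+1).  (5)

Otherwise its angle has cosine −n/(n+2), by (3). Since this angle is below 180° − θ, we obtain

n = 1, V is a triangle, cos²γ′ = 2/3.  (6)

*We claim that V is a simplex.* First suppose V has an acute angle. Then it has at least three facets meeting pairwise acutely, and two of them have the same middle facet. If V is not a simplex, each of these also has an obtuse angle, with a facet obtained by deleting the first node. By (∗), equation (5) then holds for two different values of θ, which is impossible.

Next suppose V has no acute angle. By (∗), (4) and (5), its facets are equidistant from its centre and all its angles equal one value θ. Since sin γ′ > 1/(n+1), equation (5) gives cos θ > −1/3.

Any of our faces with these properties and 90° ≤ θ < 90° + δ₂ is a cube, as we now show by induction on dimension. The polygon case is clear. In higher dimension, each cone at a face of codimension 3 is regular. Its k face angles ψ satisfy

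sin(θ/2) cos(ψ/2) = cos(π/k).

Since ψ ≥ 60°, we get k = 3 and 90° ≤ ψ ≤ θ. The facets inherit the hypotheses, so they are cubes. Then θ = 90°, and Lemma 1(b) completes the induction. But V is prime, so this case cannot occur. The claim follows.

Thus every prime factor common to two adjacent facets of P is a simplex. Choose such a V of largest dimension, and suppose dim V ≥ 2. Take two of its facets with the same middle facet.

The factor U is common to the middle facet and its other split neighbour. So U is a simplex of dimension at most dim V. Comparing inradii gives

t_y ≤ t_β ≤ 1/√2.

If (5) holds, then sin²γ′ > 1/(n+1) > sin²γ, and (4) gives t_β < t_y. If (6) holds, then t = 1/√2 and t_y = 1/√6, and (4) gives t_β = 1 + 1/√2. Both are contradictions.

So all common prime factors are segments. With (∗), this proves (b). Applied to the middle facet and each of its two neighbours, it completes (a), and (c) follows. ∎

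From now on P′ denotes an image of P under an isometry fixing o_P.

**Lemma 12.** *If rings of length 3 of P and P′ at G share two facets, then they share the third.*

*Proof.* Let the shared facets be F₁ ⊃ R₁, R₂ and F₂ ⊃ R₂, R₃. Suppose the third facets F₃ and F₃′ differ. By Lemma 2(b) we may assume that F₃ is absorbing, with short ridge R₁ = G×e′. Let e be any segment that it absorbs.

**Step 1.** *For y ∈ Φ(R₂), we have ⟨y,e⟩ = ±1 if and only if ⟨y,e′⟩ = ±1.*

By (A) and Lemma 10, the ring at R₃/e has length 3. The facet F₂ is not absorbing there. If it were, the third facet would be acute, of order at least 2 by (A). The three angles would then have sum at least

2·arccos(−√(2/3)) + arccos(1/3) = 360°.

So Φ(F₂) lies in the ℤ[√2]-span of the edge vectors of its two ridges at R₃/e. Each of these ridges shares a facet with the third ridge, which has the edge vector (e′−e)/√2. Hence ⟨y, e′−e⟩ ∈ √2·ℤ[√2]. Both ⟨y,e⟩ and ⟨y,e′⟩ lie in {0, ±1, ±√2, ±2}, so the claim follows.

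**Step 2.** *The segment e is a factor of R₂.*

Suppose R₂ extends e. Then R₂ is alike to neither R₁ nor R₃, so each of F₁ and F₂ is split or ordinary. By (R1) neither is absorbing, and by Lemma 5 they are not both split.

Let y and a be the nodes of F₂ that give R₂ and R₃. We may choose them so that ⟨y,e⟩ is −1 or −√2. The nodes of F₂ together with e′ are linearly independent and form a Coxeter diagram, necessarily of finite type. In it, e′ has a 4-bond to a, possibly a bond to y, and no other bond.

Suppose ⟨y,e⟩ = −√2. Then the component of y in R₂ contains a 4-bond. Since F₁ and F₂ are not both split, y is also connected to e′ or a. A connected diagram of finite type cannot have two 4-bonds.

So ⟨y,e⟩ = −1, and Step 1 gives ⟨y,e′⟩ = −1. The component containing e, y, e′, a must then be exactly B₄. Thus G = e×B, where B is a factor of F₂ of dimension d−4 ≥ 1.

By Step 1, F₃ absorbs no segment of B. So B is also a factor of F₃. But F₃ is not thin over R₃, contrary to Lemma 11(c).

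**Step 3.** Suppose F₃ and F₃′ absorb different sets. We may assume that F₃ absorbs e and that F₃′ has e as a factor. The facet F₃′ is thin over neither R₁ nor R₃, since it differs from each in a factor of type B.

By Lemma 11(c), e is a factor of neither F₁ nor F₂. By Step 2 and Lemma 2(a), both absorb it. All three angles are then at least 135°, contrary to (R1).

So the absorbed sets agree, and the short ridges differ: R₁ = G×e′ and R₃ = G×e″. By Steps 1 and 2, applied in P and in P′, no root of R₂ has product ±1 with e′ or e″. Hence each of F₁ and F₂ is split or has angle at least 135°. By (R1) both are split, contrary to Lemma 5. ∎

## 7. Propagation of mirrors

**Proposition 13.** *Every acute angle is balanced.*

*Proof.* We use downward induction on the order n, starting from Proposition 9. Suppose F = A⁺×B is unbalanced at G = A′×B, with n < d−2. Apply (C) with R = A×B and T = A⁺×B′, where B′ is a facet of B.

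At G₂ = A×B′, the facet F is split, and T is thin of order n+1. The facet F* is not split there. Otherwise A⁺ would be a common factor of F and F*, contrary to Lemma 11(b).

Suppose F* is acute at G₂. By induction it is balanced, so in both rings its other neighbour is the mirror image of F. By Lemma 5 both rings have length 4. So N and N′ have the same two ridges and an angle below 120°. Lemma 2(b) gives N = N′, a contradiction.

Hence F* is obtuse. A ring of length 4 containing F and F* then has Type I, and its facet across R is acute. The two rings do not both have this form, by (R3). They do not both have length 3, by Lemma 12.

After exchanging P and sP if necessary, N is therefore acute at G₂, of some order m. Thus

B = B₀×B₁, N = A×B₀⁺×B₁, dim B₀ = m.

The angle θ of F* is below 90° + δ_m ≤ 120°. By (1), its second ridge T′ extends A. This is also a ridge of N′, so A is not a factor of N′.

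Return to the ring of P at G, where the neighbours of F are N and sN′. The first is split. The second is not split, and it is not acute by Lemma 10. So this ring has length 3 or Type II.

In either case the second ridge of N′ at G is alike to A′×B₀⁺×B₁. So it is given by an unringed node z joined to the end of B₀. Since N′ is not split at G, the last node a of A satisfies ⟨a,z⟩ ∈ {−1, −√2}.

Suppose ⟨a,z⟩ = −√2. Type F₄ is excluded, so A is one of the segments f_j in a factor of type B. Deleting the end node of B₀ leaves z in a cube component. So T′ is a prism over G₂, although it extends A. This is a contradiction.

Hence ⟨a,z⟩ = −1, and T′ is alike to T. By (3), cos θ = −n/(n+2). The bound on θ forces n = m = 1. Then B₁ has dimension d−4 ≥ 1 and is a common factor of F and N′. But N′ is not thin over R, contrary to Lemma 11(c). ∎

**Lemma 14.** *In a ring of length 4, every angle is below 120° and is split or mirror.*

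*Proof.* In Type II, Proposition 13 makes H split. In Type I, it makes the two ridges of H alike. Suppose H is ordinary there.

Its angle is below 120°, so (3) forces |λ_a|² = 1/2. Thus H = X×B, where X has type A₃ and dim B = d−4 ≥ 1. The two ridges X₁×B and X₂×B arise by deleting opposite end nodes of X. The angle is 90° + δ₂, so the acute facet has order 1. Both neighbours of H are therefore prisms over their ridges, and have B as a factor.

Fix a facet B′ of B. By Lemma 11(a), H is not the middle facet at X₁×B′ or at X₂×B′. So its neighbour across X×B′ is acute at both faces. By Lemma 1(a), its new node would have to be joined to both ends of X, which is impossible. ∎

**Proposition 15.** *Every mirror angle is balanced.*

*Proof.* Consider a non-acute mirror angle of F, with nodes a, b in a component Γ. Then Γ is not of type A.

The diagram Γ − b has a leaf q ≠ a whose deletion leaves a ringed node. Otherwise Γ would be a path with only one end ringed, and hence of type A.

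Apply (C), with T obtained by deleting q. The angle of F at R ∩ T is ordinary, so both rings there have length 3 by Lemma 14. Lemma 12 gives N = N′. ∎

**Lemma 16.** *Suppose P and P′ have the same ring at G, and let R be a ridge containing G. Then they have the same ring at every facet G′ of R.*

*Proof.* The two rings at G′ share the facets F and F* through R. If both have length 3, apply Lemma 12. Otherwise each of F and F* is split or mirror at G′, by Lemma 14.

Suppose F, say, is mirror at G′. By Proposition 15, its other neighbour in both rings is the mirror image of F*. So both rings have length 4 and share three facets. By Lemmas 14 and 2(b), they share the fourth.

Suppose F and F* are both split. Then both rings are as in Lemma 11(a). If they have the same middle facet, they have the same acute facet by (R3), and the previous paragraph applies.

If the middle facets differ, then F and F* are both of the form G′×square. So R itself is a common factor of F and F*. By Lemma 11(b), in each of P and P′ the middle facet is the same at all facets of R. The middle facets agree at G, so they agree at G′, a contradiction. ∎

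**Proof of the Theorem.** Let r be the reflection in the bisector of an edge of P, and put P′ = rP. The reflection r fixes o_P.

By Proposition 7 all proper faces are Wythoffian, so r preserves each proper face containing that edge. Hence P and P′ have the same ring at any face of codimension 3 containing the edge.

The incidence graph of the ridges and the faces of codimension 3 is connected. By Lemma 16, every ring of P is a ring of P′. Therefore rP = P. The edge was arbitrary, so P is Wythoffian. This completes the induction. ∎

**Proof of the Corollary.** The ringed diagram of Section 2 is a complete invariant of a Wythoffian polytope up to similarity. For d ≥ 5 the connected diagrams are counted as follows.

| Type | Number |
|---|---|
| A_d | 2^(d−1) + 2^(⌈d/2⌉−1) − 1 |
| B_d | 2^(d−1) − 1 |
| D_d | 3·2^(d−2) − 1 |
| E₆, E₇, E₈ | 39, 127, 255 |

Adding these gives the stated numbers. ∎
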